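\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corr}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{proprs}[thm]{Properties}
\newtheorem{exmple}[thm]{Example}
\newtheorem*{exmple*}{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{claim}{\textbf{Claim}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\mhm}{\mathsf{MHM}}
\newcommand{\Ut}{\widetilde U}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\supp}{supp}

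\title{Analytic Invariance of Weights in Cohomology of\\ Variations of Hodge Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $U$ be a smooth quasi-projective variety and $\bV$ a polarizable variation of Hodge structure on $U$, quasi-unipotent at infinity. By an example of Serre, the complex manifold $U$ does not determine the mixed Hodge structure on $H^k(U,\bV)$. We show that it does determine the weight graded pieces, in particular the lowest weight part and the mixed Hodge numbers, unless $U$ is covered by non-compact rational curves. The same holds for the numbers of points over finite fields. If $U$ is not uniruled, or more generally has an integrable pluricanonical form, we show that any other quasi-projective structure on $U$ arises from a holomorphic translation along a family of abelian varieties. If such a $U$ is not covered by compact tori, all its K\"ahler compactifications are bimeromorphically equivalent. The proofs use the recent theorem on the existence of good minimal models.
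\end{abstract}

\section*{Introduction}

The Hodge structure on the cohomology of a projective manifold depends only on the complex structure, and by Chow's theorem so does the algebraic structure. For an open manifold $U$ the situation is different. Deligne \cite{De} constructs the mixed Hodge structure on $H^k(U)$ from a \emph{good compactification}, that is, a compact manifold $X\supset U$ such that $X\setminus U$ is a divisor with simple normal crossings. Call two compactifications \emph{equivalent} if the identity of $U$ extends to a bimeromorphic map between them. Equivalent K\"ahler compactifications give the same mixed Hodge structure. Inequivalent ones may not even give the same weights.

\begin{exmple*}[Serre, see {\cite[Example 4.19]{PSt}}]
The manifold $\C^*\times\C^*$ is Zariski open in $\bP^1\times\bP^1$, and also in a ruled surface over an elliptic curve $E$. In the first case its $H^1$ is $\Q(-1)^2$, in the second case it is $H^1(E)$.
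\end{exmple*}

Now let $\bV$ be a polarizable variation of rational Hodge structure of weight $n$ on $U$ whose local monodromy along $X\setminus U$ is quasi-unipotent. (This is automatic if $\bV$ is defined over $\Z$.) Then $X$ puts a mixed Hodge structure on $H^k(U,\bV)$ \cite{Sa}. Peters and Saito \cite{PS} prove that its lowest weight part $W_{k+n}$ is the image of $IH^k(X,\bV)$, and that this image does not change under projective modifications of $X$. They point to the example above as the reason for fixing an equivalence class of compactifications. This leaves two questions. Which manifolds have inequivalent compactifications, and how much of the Hodge theory of $(U,\bV)$ belongs to the complex manifold $U$?

Sakai \cite{Sak} observed that the \emph{integrable} pluricanonical forms, the holomorphic sections $\sigma$ of $K_U^{\otimes m}$ with $\int_U|\sigma|^{2/m}<\infty$, are meromorphic on every good compactification. If $U$ is of logarithmic general type there are enough of them to make all compactifications equivalent; compare \cite{KO}. For surfaces, Nishino and Suzuki \cite[Ch.~III]{NS} studied the essential singularities of analytic isomorphisms and their relation with the logarithmic Kodaira dimension. Outside general type uniqueness can fail even without rational curves, as Kodaira's logarithmic transformations of elliptic surfaces show.

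Our main result says that a single integrable form is enough to answer both questions.

\begin{thm*}
Let $U$ be a connected complex manifold with a good projective compactification $X$. Assume that $U$ has a non-zero integrable pluricanonical form, as it does when $X$ is not uniruled. Let $X'$ be any other good K\"ahler compactification of $U$.

\noindent{\rm a)} If $U$ is not covered by compact tori of positive dimension, $X'$ is equivalent to $X$. In general, an abelian scheme $A$ acts on a dense Zariski-open subset of $U$, and every $A$-invariant rational function on $X$ is meromorphic on $X'$. If $X'$ is projective, the two algebraic structures on this subset differ, after a finite base change, by the translation by a holomorphic section of $A$.

\noindent{\rm b)} Let $X'$ be projective and let $\bV$ be quasi-unipotent at infinity for $X$ and for $X'$. Then for all $k$ and $w$ the Hodge structures $\Gr^W_wH^k(U,\bV)$ defined by $X$ and by $X'$ are isomorphic. In particular the images of $IH^k(X,\bV)$ and $IH^k(X',\bV)$ in $H^k(U,\bV)$ are isomorphic Hodge structures.

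\noindent{\rm c)} If $X'$ is projective, the two algebraic varieties with underlying manifold $U$ have models over a finitely generated ring $\Lambda\subset\C$ with the same number of points over every finite field $\bF$, for every homomorphism $\Lambda\to\bF$.

\noindent Assertions {\rm b)} and {\rm c)} also hold without an integrable form, provided $U\subset X$ is not covered by non-compact rational curves.
\end{thm*}

So biholomorphic non-uniruled varieties have the same mixed Hodge numbers, although they need not be isomorphic. Assertion b) cannot be improved in any of the obvious ways. The lowest weight part may move inside $H^k(U,\bV)$, the two mixed Hodge structures need not be isomorphic, and a form with logarithmic poles cannot replace the integrable one. Examples are given in \S~\ref{sec5}.

The proof runs as follows. The integrable forms define a fibration which is meromorphic on every compactification. On a good minimal model the boundary of a general fibre has codimension at least two, so this fibre has only one algebraic structure (\S~\ref{sec1}). After flattening, the two given structures turn out to agree on \emph{all} fibres. The theory of mixed Hodge modules, recalled in \S~\ref{sec2}, then gives b), and the same argument gives c) (\S~\ref{sec3}). For a) we regard the identity maps of the fibres as points of a cycle space and study their Zariski closure (\S~\ref{sec4}).

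Two remarks on the scope are in order. First, we use the existence of good minimal models, proved in the recent preprints \cite{OA,HJL} and stated as Theorem~\ref{gmm} below. If $U$ has an integrable form and its logarithmic Kodaira dimension is at least $\dim U-3$, the case we need was known before, by abundance for threefolds and \cite{GL}. The comparison result of \S~\ref{sec3}, Theorem~\ref{criterion}, does not use minimal models. Second, we do not prove b) for a non-projective $X'$, because our argument needs the algebraic theory of mixed Hodge modules. By a), such an $X'$ can exist only if $U$ is covered by tori.

\section{Integrable forms and minimal models}\label{sec1}

Throughout, $U$ is a connected complex manifold of dimension $d$ and $X$ is a good projective compactification, with boundary $D$. Algebraic notions on $U$ refer to $X$ unless we say otherwise.

\begin{lemma}[\cite{Sak}]\label{sakai}
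Let $X'$ be any good compactification of $U$. A holomorphic section of $K_U^{\otimes m}$, $m\ge1$, is integrable if and only if it is meromorphic on $X'$ with poles of order at most $m-1$.
\end{lemma}
\begin{proof}
Near a boundary point write the section as $h\,(dz_1\wedge\dots\wedge dz_d)^m$, the boundary being $z_1\cdots z_r=0$. If $|h|^{2/m}$ is integrable, the mean value inequality gives $|h|^{2/m}\le C|z_1\cdots z_r|^{-2}$, so $h$ is meromorphic. Finally, $|z|^{-2a/m}$ is integrable near $0$ exactly when $a<m$.
\end{proof}

We shall use two results from the literature.

\begin{thm}[\cite{OA,HJL}, {\cite[Cor.~2.9]{HX}}]\label{gmm}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair, with $\Delta$ a $\Q$-divisor and $K_X+\Delta$ pseudo-effective. There is a finite sequence $X\dashrightarrow Y$ of $(K_X+\Delta)$-flips and divisorial contractions such that $K_Y+\Delta_Y$ is semi-ample.
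\end{thm}

Here \cite{OA,HJL} give the existence of a good minimal model, and \cite{HX} shows that one is then reached by a minimal model program. If $X$ is not uniruled, $K_X$ is pseudo-effective \cite{BDPP}. The theorem then provides a non-zero pluricanonical form on $X$, and its restriction to $U$ is integrable.

\begin{thm}[Levi, Siu \cite{Siu}]\label{siu}
Let $Z$ be a normal complex space, $S\subset Z$ an analytic subset of codimension at least two, and $M$ a projective variety or a compact K\"ahler manifold. Every holomorphic map $Z\setminus S\to M$ extends to a meromorphic map $Z\dashrightarrow M$.
\end{thm}

For projective $M$ this is Levi's extension theorem for meromorphic functions. For K\"ahler $M$ it is proved in \cite{Siu} when $Z$ is smooth, and the general case reduces to this one. Indeed, locally $Z$ is a finite cover of a ball, of degree $r$ say. Off a subset of codimension two the ball maps to the $r$-th symmetric power of $M$. The Zariski closure of the image is bimeromorphic to a compact K\"ahler manifold \cite{Va}, so this map extends. The closure of the original graph is then a component of the resulting incidence variety.

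\begin{prop}\label{fibration}
Assume that $U$ has a non-zero integrable pluricanonical form. Then there are a morphism $\pi:Y\to B$ of normal projective varieties, a smooth dense Zariski-open $B_0\subset B$, and a dense Zariski-open $W\subset U$ with an algebraic open embedding $W\subset\pi^{-1}(B_0)$, such that:

\noindent{\rm 1)} for every good compactification $X'$ of $U$, the set $W$ is Zariski open in $X'$ and $\pi|_W$ is meromorphic on $X'$;

\noindent{\rm 2)} $W\to B_0$ is a submersion, and for $b\in B_0$ the fibre $Y_b$ is irreducible and normal, with $Y_b\setminus W_b$ of codimension at least two.
\end{prop}
\begin{proof}
Let $\sigma\ne0$ be an integrable section of $K_U^{\otimes m}$. By Lemma~\ref{sakai} the set $W'=\{\sigma\neq0\}\subset U$ is Zariski open in every good compactification. On $X$ put
\[
\Delta=\Bigl(1-\frac1{2m}\Bigr)D,\qquad N=\frac1m\operatorname{div}(\sigma)+\Delta .
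\]
The pair $(X,\Delta)$ is klt and $N\sim_\Q K_X+\Delta$. Each component of $D$ has coefficient at least $1/(2m)$ in $N$. So $N$ is effective, and its support is exactly $X\setminus W'$.

Let $X\dashrightarrow Y$ be as in Theorem~\ref{gmm}. A curve contracted at some step is negative on the transform of $N$, hence lies in its support. Therefore $W'$ is not touched by any step and embeds in $Y$. No step extracts a divisor, so every prime divisor in $Y\setminus W'$ is a component of the transform $N_Y$.

Let $\pi:Y\to B$ be the morphism with connected fibres defined by the semi-ample divisor $N_Y$. On a general fibre $N_Y$ is effective and numerically trivial, hence zero. So $N_Y$ does not dominate $B$, and 2) holds for a small enough $B_0$ and $W=W'\cap\pi^{-1}(B_0)$.

The map $\pi$ is given by the sections of $l(K_X+\Delta)$ for a sufficiently divisible $l$. These are $l$-canonical forms with poles of order less than $l$. By Lemma~\ref{sakai} they are integrable, and hence meromorphic on $X'$. This gives 1).
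\end{proof}

We may shrink $B_0$, and $W$ with it, without affecting 1) and 2). For $b\in B_0$ let $A_b$ be the identity component of the group of automorphisms of $Y_b$ which preserve $W_b$. The second part of the next lemma is of a familiar kind; compare \cite{Ha,Am}.

\begin{lemma}\label{group}
{\rm 1)} Let $(\psi_t)$ be a holomorphic family of biholomorphisms of $W_b$, parametrized by a connected manifold and containing the identity. Then every $\psi_t$ is the restriction of an element of $A_b$.

\noindent{\rm 2)} After shrinking $B_0$, the $A_b$ are the fibres of an abelian scheme $A\to B_0$ acting on $W$.
\end{lemma}
\begin{proof}
1) We may assume that $t$ runs over a disc and that $\psi_0$ is the identity. The holomorphic vector field $v_t=(\partial_t\psi_t)\circ\psi_t^{-1}$ on $W_b$ extends to $Y_b$, since $Y_b$ is normal and $Y_b\setminus W_b$ has codimension at least two. So $t\mapsto v_t$ is a holomorphic map to the Lie algebra of $\Aut(Y_b)$. Let $a_t\in\Aut(Y_b)$ solve $(\partial_ta_t)a_t^{-1}=v_t$ with $a_0=1$. Then $a_t=\psi_t$ on $W_b$, because both solve the same differential equation. Hence $a_t$ preserves $W_b$ and lies in $A_b$.

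2) The corresponding group of the generic fibre spreads out to a smooth group scheme $A$ over a smaller $B_0$, with fibres $A_b$. By Chevalley's theorem we may assume that $A$ is an extension of an abelian scheme by a smooth affine group scheme with connected fibres. It suffices to find one $b$ for which $A_b$ has no subgroup $\mathbb G_a$ or $\mathbb G_m$.

Divide $\sigma$ by the $m$-th power of a local holomorphic volume form on $B_0$. This gives nowhere vanishing $m$-canonical forms $\sigma_b$ on the fibres $W_b$. By Fubini's theorem we can choose $b$ with $\sigma_b$ integrable. Holomorphic functions on $W_b$ are constant, so each element of $A_b$ multiplies the measure $|\sigma_b|^{2/m}$ by a constant. The total mass is finite, so the constant is $1$.

Suppose that $H\subset A_b$ is isomorphic to $\mathbb G_a$ or $\mathbb G_m$, and let $a\in H$ correspond to the number $2$. For every $y\in Y_b$ the sequence $a^jy$ converges to a fixed point of $H$. By Poincar\'e recurrence, almost every $y$ is therefore fixed by $H$. This contradicts the faithfulness of the action.
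\end{proof}

\section{Mixed Hodge modules}\label{sec2}

We need only the following part of Saito's theory for algebraic varieties.

\begin{proprs}[{\cite[3.27 and \S4]{Sa}}]\label{props}
A) There are categories $D^{\rm b}\mhm(Z)$ with functors $f^*,f_!,f_*$ and a duality, which lift those for constructible complexes of $\Q$-vector spaces. On a point, $\mhm$ is the category of graded polarizable mixed Hodge structures.

\noindent B) The functor $f_!$ commutes with base change. For complementary open and closed embeddings $j$ and $i$ there is a distinguished triangle $j_!j^*\to\mathrm{id}\to i_*i^*\to[1]$.

\noindent C) On a smooth variety, the mixed Hodge modules whose perverse sheaf is a shifted local system are the admissible variations of mixed Hodge structure. This identification is compatible with pull-back, up to shift. A polarizable variation of Hodge structure which is quasi-unipotent at infinity is admissible.
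\end{proprs}

Thus, if $\bV$ is such a variation on $U$ and $Z\to U$ is a morphism of varieties, $H^k_c(Z,\bV)$ carries a mixed Hodge structure. We write $\bV$ for all its pull-backs. To compare two such structures we use the following notion.

\begin{dfn}
Two mixed Hodge structures on the same $\Q$-vector space $H$ are \emph{congruent} if $H$ has a finite filtration by subspaces which are substructures for both, such that the two structures induced on each graded piece are equal. Congruence of two representations of a group on the same finite dimensional vector space is defined in the same way.
\end{dfn}

\begin{lemma}\label{serre}
{\rm 1)} Let $H'\to H\to H''$ be an exact sequence of vector spaces with two structures each, the maps being morphisms for both. If the structures are congruent on $H'$ and on $H''$, they are congruent on $H$.

\noindent{\rm 2)} Congruent graded polarizable mixed Hodge structures have isomorphic $\Gr^W_w$ for every $w$. Congruent representations have the same character.
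\end{lemma}
\begin{proof}
1) Congruence passes to a common substructure and to a common quotient by taking the induced filtration. It passes to an extension by joining the two filtrations.

2) The functor $\Gr^W_w$ is exact, polarizable Hodge structures form a semisimple category, and traces are additive.
\end{proof}

\section{Fibrewise equal algebraic structures and the main theorem}\label{sec3}

In this section $X'$ is a second good \emph{projective} compactification of $U$. Let $U_1\subset X$ and $U_2\subset X'$ be the two algebraic varieties with underlying manifold $U$. A subset or a map is called \emph{bi-algebraic} if it is algebraic for both structures. The two structures on a bi-algebraic subset $Z\subset U$ are equal if and only if the diagonal of $Z$ is algebraic in $U_1\times U_2$, because a holomorphic map of reduced varieties with algebraic graph is a morphism.

\begin{dfn}\label{agree}
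We say that $U_1$ and $U_2$ \emph{agree along a fibration} if there are a dense subset $W\subset U$, Zariski open for both structures, and a bi-algebraic submersion $\pi:W\to B_0$ with connected fibres onto a smooth quasi-projective variety, such that the two structures are equal on every fibre $W_b$.
\end{dfn}

Fix a prime $\ell$. If $K\subset\C$ is a finitely generated field over which $U_1$ and $U_2$ are defined, comparison with \'etale cohomology gives two actions of $\Gal(\bar K/K)$ on $H^k_c(U,\Q_\ell)$.

\begin{thm}\label{criterion}
Suppose that $U_1$ and $U_2$ agree along a fibration. Let $\bV$ be a polarizable variation of Hodge structure on $U$, quasi-unipotent at infinity for $X$ and for $X'$. Then the two mixed Hodge structures on $H^k_c(U,\bV)$ are congruent, and so are those on $H^k(U,\bV)$. For $K$ large enough, the two Galois representations on $H^k_c(U,\Q_\ell)$ are congruent.
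\end{thm}

The hypothesis says nothing about $U\setminus W$, and the first task is to control this part. By the flattening theorem \cite{RG}, after shrinking $B_0$ we can choose a projective compactification $B$ of $B_0$ such that the closure in $X\times B$ of the graph of $\pi$ is flat over $B$. Let $\Ut$ be the closure of the graph in $U\times B$, with its projections
\[
U\xleftarrow{\ \rho\ }\Ut\xrightarrow{\ f\ }B .
\]
The classical closure is the Zariski closure for either structure, so this diagram is bi-algebraic. The map $\rho$ is proper and birational, and $W$ is a dense open subset of $\Ut$. Being flat, $f$ is open for the classical topology, and its non-empty fibres $\Ut_b$ have pure dimension $e=d-\dim B$. We regard them as reduced closed subsets of $U$.

\begin{lemma}\label{allfibres}
The two algebraic structures on $\Ut_b$ are equal for every $b\in B$.
\end{lemma}
\begin{proof}
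Embed $U$ diagonally in $X\times X'$, and let $L$ be a very ample line bundle on $X\times X'$. For a subset $S\subset U$ let $h_S(k)$ be the dimension of the space of restrictions to $S$ of global sections of $L^k$. For large $k$ it is a polynomial in $k$ whose degree is the dimension of the Zariski closure of $S$ in $X\times X'$. By hypothesis $h_{W_c}(k)=O(k^e)$ for each $c\in B_0$. Fix $b\in B$ with $\Ut_b$ non-empty.

\begin{claim}
For each $k$ we have $h_{W_c}(k)\ge h_{\Ut_b}(k)$ for all $c$ in a dense open subset of $B_0$ (for the classical topology).
\end{claim}
Let $r=h_{\Ut_b}(k)$. There are sections $s_1,\dots,s_r$ of $L^k$ and points $x_1,\dots,x_r$ of $\Ut_b$ with $\det(s_i(x_j))\ne0$. The determinant stays non-zero when each $x_j$ moves in a small neighbourhood $O_j\subset\Ut$. Since $f$ is open, $\bigcap_jf(O_j)$ is a neighbourhood of $b$, and $f(O_j\cap W)$ is open and dense in $f(O_j)$. So some fibre $W_c$ meets every $O_j$. Hence the determinant does not vanish identically on the $r$-fold fibre product of $W$ over $B_0$. This fibre product is a connected complex manifold, so the determinant is non-zero on a dense open subset of it. The image of this subset in $B_0$ is open and dense, which proves the claim.

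By Baire's theorem one $c$ works for all $k$. Therefore the Zariski closure of $\Ut_b$ in $X\times X'$ has dimension at most $e$. If $C$ is an irreducible component of $\Ut_b$, its diagonal is a closed irreducible analytic subset of $U_1\times U_2$ of dimension $e$. Its Zariski closure is irreducible of the same dimension, so the two coincide. Thus the diagonal of $\Ut_b$ is algebraic.
\end{proof}

The next step rests on the fact that the Leray spectral sequence is one of mixed Hodge structures; see \cite{Sa}, and \cite{Ar} for a motivic version.

\begin{lemma}\label{strata}
Let $Z\subset\Ut$ be a locally closed subvariety for both structures. The two mixed Hodge structures on $H^k_c(Z,\bV)$ are congruent. For $K$ large enough, so are the two Galois representations on $H^k_c(Z,\Q_\ell)$.
\end{lemma}
\begin{proof}
We use induction on $\dim Z$. By Property~\ref{props}.B and Lemma~\ref{serre} we may remove from $Z$ any closed bi-algebraic subset of smaller dimension. The singular locus is such a subset, so we may assume that $Z$ is smooth and connected. The closure $S$ of $f(Z)$ in $B$ is the same for both structures. Remove the inverse image of the singular locus of $S$, and then the critical locus of $Z\to S$; both are bi-algebraic. Finally replace $S$ by a dense Zariski-open subset and $Z$ by its inverse image. We arrive at a submersion $f:Z\to S$ onto a smooth connected variety such that the sheaves $R^qf_!\bV$ and $R^qf_!\Q$ are local systems.

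Each of the two structures on $Z$ lifts $Rf_!\bV$ to an object of $D^{\rm b}\mhm(S)$. By Property~\ref{props}.C the cohomology objects are admissible variations on the local systems $R^qf_!\bV$. By base change the fibre of such a variation at $b$ is the mixed Hodge structure $H^q_c(Z_b,\bV)$. By Lemma~\ref{allfibres} the smooth variety $Z_b$ is the same for both structures. So the two variations are equal, and hence so are the two mixed Hodge modules.

Now consider the Leray spectral sequence
\[
E_2^{p,q}=H^p_c(S,R^qf_!\bV)\ \Longrightarrow\ H^{p+q}_c(Z,\bV).
\]
Its underlying spectral sequence of vector spaces is topological. Truncation in $D^{\rm b}\mhm(S)$ makes it a spectral sequence of mixed Hodge structures in two ways. These coincide on $E_2$, and therefore on its subquotient $E_\infty$. So the Leray filtration exhibits the congruence.

For the Galois statement, choose $b\in S$. Enlarge $K$ so that all the varieties and maps used, the point $b$, and the algebraic isomorphism between the two copies of $Z_b$ are defined over $K$. The two structures give two actions of
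\[
\pi_1(S_K,b)=\pi_1(S_{\bar K},b)\rtimes\Gal(\bar K/K)
\]
on $H^q_c(Z_b,\Q_\ell)$. They agree on the first factor because the topological monodromy is the same, and on the second by the choice of $K$. So the two lisse sheaves $R^qf_!\Q_\ell$ on $S_K$ are equal, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
The map $\rho^*:H^k_c(U,\bV)\to H^k_c(\Ut,\bV)$ is a morphism for both structures. It is injective, since a resolution of $\Ut$ maps properly and with degree one to the manifold $U$. So Lemmas~\ref{strata} and~\ref{serre} give the assertion for $H^k_c(U,\bV)$, and likewise for $H^k_c(U,\Q_\ell)$. Finally, $H^k(U,\bV)$ is dual to $H_c^{2d-k}(U,\bV^\vee)(d)$ for both structures, by the same topological pairing.
\end{proof}

We say that $U_1$ is \emph{covered by non-compact rational curves} if a general point of $U_1$ lies on a rational curve in $X$ which meets $D$. We can now prove assertions b) and c) of the Introduction.

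\begin{thm}\label{mainresult}
Assume that
\begin{itemize}
\item[{\rm(i)}] $U$ has a non-zero integrable pluricanonical form, or
\item[{\rm(ii)}] $U_1$ is not covered by non-compact rational curves.
\end{itemize}
Then $U_1$ and $U_2$ agree along a fibration. Hence, for $\bV$ as in Theorem~\ref{criterion}, the two mixed Hodge structures on $H^k(U,\bV)$ are congruent, and
\[
\Gr^W_wH^k(U_1,\bV)\cong\Gr^W_wH^k(U_2,\bV)\qquad\text{for all }k,w .
\]
Moreover $U_1$ and $U_2$ have models $\mathcal U_1,\mathcal U_2$ over a finitely generated ring $\Lambda\subset\C$ such that $\#\,\mathcal U_1(\bF)=\#\,\mathcal U_2(\bF)$ for every homomorphism from $\Lambda$ to a finite field $\bF$.
\end{thm}
\begin{proof}
\textit{Case} (i). Take $W\to B_0$ from Proposition~\ref{fibration}. It is bi-algebraic by 1). By 2) and Theorem~\ref{siu}, a holomorphic map from $W_b$ to a projective variety extends meromorphically to $Y_b$, and so is algebraic by Chow's theorem. Applying this to the inclusion $W_b\to X'$ shows that the two structures on $W_b$ are equal.

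\textit{Case} (ii). Let $X\dashrightarrow R_0$ be the maximal rationally connected fibration \cite[IV.5]{Ko}. On a dense open subset of $X$ it is a smooth proper morphism, and $R_0$ is not uniruled \cite{GHS}. Any two points of a general fibre lie on a rational curve. So by (ii) a general fibre does not meet $D$: it is a compact submanifold of $U$. Its normal bundle is trivial, so the general fibres form a dense open subset of a generically smooth irreducible component $\mathcal H$ of the Hilbert scheme of $U_1$.

The Hilbert schemes of $U_1$ and $U_2$ have the same underlying analytic space, the Douady space of $U$. Thus $\mathcal H$ and its universal family carry two algebraic structures. Let $R\subset\mathcal H$ be the set of smooth points over which the family is smooth and its evaluation map to $U$ is \'etale. It is non-empty, and Zariski open for both structures. Let $r:F\to R$ be the family. For the first structure $F\to U$ is \'etale and birational, hence injective. So $F$ is a subset of $U$ which is Zariski open for both structures.

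With its first structure $R$ is not uniruled, so it has a non-zero integrable form. Case (i) gives a fibration $W^R\to B_0$ along which the two structures of $R$ agree. Put $W=r^{-1}(W^R)$; then $W\to B_0$ is a bi-algebraic submersion with connected fibres. Sending $y\in W^R_b$ to the diagonal of $r^{-1}(y)$ defines a holomorphic map from $W^R_b$ to the Hilbert scheme of $X\times X'$. As in case (i), this map is algebraic. So the diagonal of $W_b$ is algebraic, as required.

In both cases Theorem~\ref{criterion} and Lemma~\ref{serre} give the assertion on Hodge structures. They also show that the two Galois representations on $H^k_c(U,\Q_\ell)$ have the same character. Choose a normal $\Lambda$ with fraction field $K$, with $\ell$ invertible in $\Lambda$, and such that the compactly supported $\ell$-adic cohomology sheaves of the two models are lisse on $\operatorname{Spec}\Lambda$. The Grothendieck--Lefschetz trace formula then gives the last assertion.
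\end{proof}

For $w=k+n$ the graded piece is the lowest weight part. The statement about intersection cohomology in b) therefore follows from the theorem of Peters and Saito \cite{PS}.

\section{K\"ahler compactifications and translations}\label{sec4}

We now prove assertion a). A subset of a compact complex space is \emph{constructible} if it is a Boolean combination of closed analytic subsets. By the Chevalley--Remmert theorem, constructible sets are stable under projections. Hence any set defined from constructible sets by quantifiers is constructible.

\begin{thm}\label{structure}
Assume that $U$ has a non-zero integrable pluricanonical form, and let $W\to B_0$ and $A\to B_0$ be as in \S~\ref{sec1}. Let $X'$ be a good K\"ahler compactification of $U$.

\noindent{\rm 1)} Every $A$-invariant rational function on $X$ is meromorphic on $X'$.

\noindent{\rm 2)} Suppose that $X'$ is projective. After shrinking $B_0$, there are a finite \'etale cover $B'\to B_0$ and a holomorphic section $s$ of $A$ over $B'$ such that translation by $s$ is an algebraic isomorphism from $W\times_{B_0}B'$ with the structure given by $X$ onto $W\times_{B_0}B'$ with the structure given by $X'$.
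\end{thm}
\begin{proof}
Let $e=d-\dim B$. The complement of $W$ in $\pi^{-1}(B_0)\subset Y$ has codimension at least two. By Theorem~\ref{siu}, the closure $G$ of the diagonal of $W$ in $\pi^{-1}(B_0)\times X'$ is analytic. It is irreducible and proper over $B_0$. Over the complement $B_1\subset B_0$ of a nowhere dense analytic subset, the fibre $G_b$ is the closure of the diagonal of $W_b$. These fibres form an analytic family of $e$-cycles. We get a holomorphic map
\[
c:B_1\to B\times\mathcal C,\qquad c(b)=(b,G_b),
\]
where $\mathcal C$ is the cycle space of $Y\times X'$ \cite{Ba}. The irreducible components of $\mathcal C$ are compact, because $Y\times X'$ embeds in a compact K\"ahler manifold \cite{Fu,Li}. Let $T$ be the smallest closed analytic subset of $B\times\mathcal C$ containing $c(B_1)$. Since $B_1$ is a connected manifold, $T$ is irreducible, and hence compact. Write $\tau:T\to B$ for the projection and $\Gamma_t\subset Y\times X'$ for the support of the cycle attached to $t\in T$.

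\begin{claim}
After shrinking $B_0$, there is a smooth dense Zariski-open $T_0\subset T$ such that
\begin{itemize}
\item[(a)] $\tau:T_0\to B_0$ is a surjective submersion with connected fibres;
\item[(b)] for $t\in T_0$, the set $\Gamma_t\cap(W\times W)$ is the graph of a biholomorphism $\psi_t$ of $W_{\tau(t)}$, and $\psi_t$ depends holomorphically on $t$.
\end{itemize}
\end{claim}

\noindent\textit{Proof of the Claim.}
Let $\widetilde T\to\widehat B\to B$ be the Stein factorization for a resolution $\widetilde T$ of $T$ which is an isomorphism over the smooth locus $T_{\rm reg}$. Over a dense Zariski-open subset of $B$, the map $\widehat B\to B$ is a connected unramified covering. It stays connected when nowhere dense analytic subsets are removed from the base. Since $c(B_1)$ is Zariski dense in $T$, the complement of $c^{-1}(T_{\rm reg})$ in $B_1$ is such a subset, and away from it $c$ defines a section of the covering. So the covering has degree one, and the general fibre of $\widetilde T\to B$ is smooth and connected. Hence (a) can be arranged for any dense Zariski-open subset of $T_{\rm reg}$, by restricting it over a smaller $B_0$.

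Consider the set of $t\in T$ for which $\Gamma_t\cap(W\times W)$ is the graph of a bijection of $W_{\tau(t)}$. It is constructible, because $W$ and the graph of $\pi|_W$ are constructible for both $Y$ and $X'$. It contains $c(B_1)$, where the bijection is the identity. So it contains a dense Zariski-open $T_0\subset T_{\rm reg}$, which we take to satisfy (a). The union of the graphs over $T_0$ is an analytic set of pure dimension $\dim T+e$. It maps bijectively, hence biholomorphically, onto the manifold $T_0\times_{B_0}W$. This gives (b) and proves the Claim.

\medskip
For $b$ in the dense set $c^{-1}(T_0)$, the connected family $(\psi_t)_{\tau(t)=b}$ contains the identity. By Lemma~\ref{group} it lies in $A_b$. The points $t$ over such $b$ are dense in $T_0$, and $A\to B_0$ is proper. So for \emph{every} $t\in T_0$ there is a unique $s(t)\in A_{\tau(t)}$ with
\[
\psi_t(x)=s(t)\cdot x\qquad(x\in W_{\tau(t)}).
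\]
These equations show that the graph of $s$ is a closed analytic subset of $T_0\times_{B_0}A$. It is proper and bijective over $T_0$, so $s$ is holomorphic. By construction the set
\begin{equation}\label{eqn:graph}
\{(t,x,s(t)\cdot x):t\in T_0,\ x\in W_{\tau(t)}\}\ \subset\ T\times Y\times X'
\end{equation}
is constructible.

Let $h$ be an $A$-invariant rational function on $X$. Its domain of definition $W_h\subset W$ is $A$-invariant, and the graph of $h$ over $W_h$ is
\[
\{(s(t)\cdot x,\,h(x)):t\in T_0,\ x\in W_h,\ \pi(x)=\tau(t)\}\ \subset\ X'\times\bP^1 .
\]
By \eqref{eqn:graph} this set is constructible. So its closure is analytic, and $h$ is meromorphic on $X'$. This proves 1).

If $X'$ is projective, so is $T$. After shrinking $B_0$, the smooth surjective morphism $T_0\to B_0$ has a section over a finite \'etale cover $B'$. Pull $s$ back to $B'$. By \eqref{eqn:graph}, translation by $s$ is then a biholomorphism whose graph is algebraic when the source has the structure given by $X$ and the target the one given by $X'$. This proves 2).
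\end{proof}

\begin{corr}\label{unique}
Assume that $U$ has a non-zero integrable pluricanonical form, and that compact tori of positive dimension in $U$ do not cover a dense open subset. Then:

\noindent{\rm 1)} every good K\"ahler compactification of $U$ is projective and equivalent to $X$, so that the mixed Hodge structure on $H^k(U,\bV)$ does not depend on the compactification;

\noindent{\rm 2)} every biholomorphism from $U$ to a smooth quasi-projective variety is algebraic, and in particular so is every holomorphic automorphism of $U$.
\end{corr}
\begin{proof}
The orbits of $A$ are compact tori in $U$, and $A$ acts faithfully. So $A=0$. By Theorem~\ref{structure} all rational functions on $X$ are meromorphic on any good K\"ahler compactification $X'$, so $X'$ is equivalent to $X$. Being K\"ahler and Moishezon, $X'$ is projective, and it defines the same algebraic structure on $U$. This gives 1). For 2), apply 1) to a good projective compactification of the target.
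\end{proof}

\section{Examples}\label{sec5}

The first example, a classical toroidal group, shows that in Theorem~\ref{mainresult} ``integrable'' cannot be weakened to ``logarithmic'', even if this is required for both structures.

\begin{exmple}
Let $0<|q_1|,|q_2|<1$, and let $U$ be the quotient of $\C^*\times\C^*$ by the cyclic group generated by $(q_1,q_2)$. The $i$-th projection makes $U$ a principal $\C^*$-bundle over $E_i=\C^*/q_i^{\Z}$, and hence a Zariski-open subset of a ruled surface $X_i$. The form $dz_1\wedge dz_2/(z_1z_2)$ has logarithmic poles on both $X_1$ and $X_2$. The two lowest weight parts of $H^1(U)$ are $H^1(E_1)$ and $H^1(E_2)$. They are not isomorphic unless $E_1$ and $E_2$ are isogenous.
\end{exmple}

In the next two examples $E$ is an elliptic curve with flat coordinate $w$, and the hypotheses of Theorem~\ref{mainresult} are satisfied.

\begin{exmple}[the lowest weight part moves]
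Let $U=E\times(\C\setminus\{0,1\})$. The form $(dw\wedge dz)^3/(z^2(z-1)^2)$ is integrable. For a non-zero period $\gamma$ of $E$, consider the holomorphic automorphism
\[
g(w,z)=\Bigl(w+\frac{\gamma}{2\pi i}\log z,\ z\Bigr).
\]
For the standard embedding of $U$ in $E\times\bP^1$ we have $W_1H^1(U)=H^1(E)$. Composing the embedding with $g$ gives a compactification for which $W_1H^1(U)=g^*H^1(E)$. The complexification of this subspace contains $dw+\gamma\,dz/(2\pi iz)$, so the two subspaces are different.
\end{exmple}

\begin{exmple}[extension classes change]
Let $S$ be the complement of the curves $x=1$, $x=2$, $z=2$, $z=3$ in the affine quadric $xy=z(z-1)$. Put $L_j=\{x=0,\ z=j\}$ for $j=0,1$. Then $L_0+L_1=\operatorname{div}(x)$. The class of $L_1$ generates $H^2$ of the quadric. It remains non-zero in $H^2(S)$, since the removed curves are irreducible principal divisors. For $a\in E$ let
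\[
U_a=(E\times S)\setminus\bigl(\{0\}\times L_0\ \cup\ \{a\}\times L_1\bigr).
\]
The form $(dw\wedge dx\wedge dz)^3/\bigl((x-1)(x-2)(z-2)(z-3)\bigr)^2$ is integrable on $U_a$. If $\alpha\in\C$ lifts $a$, the translation $w\mapsto w+\alpha z$ is a biholomorphism $U_0\to U_a$.

The Gysin sequence gives an extension
\[
0\to H^3(E\times S)\to H^3(U_a)\to\Q(-2)\to0 .
\]
Its class is the Abel--Jacobi class of $\{0\}\times L_0+\{a\}\times L_1$, a cycle rationally equivalent to $((a)-(0))\times L_1$. Up to sign, the class is therefore the image of $a$ under
\[
E\otimes\Q=\Ext^1\bigl(\Q(-2),H^1(E)\otimes\Q[L_1]\bigr)\to\Ext^1\bigl(\Q(-2),H^1(E)\otimes H^2(S)\bigr).
\]
This map is injective, because $H^1(E)\otimes H^2(S)$ has only odd weights. So the extension splits exactly when $a$ is a torsion point. For the other $a$, the space $\Hom(\Q(-2),H^3(U_a))$ has smaller dimension than for $a=0$. Hence $H^3(U_0)$ and $H^3(U_a)$ are congruent mixed Hodge structures which are not isomorphic.
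\end{exmple}

\end{document}
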